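# Nonlinear stability and instability of relativistic star clusters and of Vlasov shells around a black hole

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study static solutions of the spherically symmetric, asymptotically flat Einstein–Vlasov system whose distribution function decreases with the particle energy. The centre is either regular or a black hole. We prove that the linear stability criterion, positivity of the constrained second variation of the mass, implies global existence and nonlinear stability for all time. We also prove that linear instability implies nonlinear instability. Neither theorem requires the static solution to be small. In particular, isotropic clusters of central redshift at most 1/25 and small shells around a Schwarzschild black hole are nonlinearly stable, and clusters of large redshift are nonlinearly unstable.

## 1. Introduction

### 1.1 Previous results

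The Einstein–Vlasov system has many static solutions. They include star clusters with a regular centre [R, RaR] and shells orbiting a black hole [R, J, GRS]. Their stability has been studied since Zel'dovich–Podurets [ZP] and Ipser–Thorne [IT]. The Newtonian problem is understood at the nonlinear level [GR, LMR]. In general relativity the stability results for these solutions are linear:

- Hadžić and Rein [HR1, HR2] proved linear stability of isotropic clusters of small redshift.
- Hadžić, Lin and Rein [HLR] proved linear instability at large redshift.
- Günther, Rein and Straub [GRS] characterised linear stability by a Birman–Schwinger principle and verified it for small shells around a black hole.

The nonlinear results concern vacuum backgrounds. They cover Minkowski space [RR, FJS, LT] and Schwarzschild with matter that disperses [V]. Recently Eo [E] treated small amounts of matter on bound Schwarzschild orbits, for long but finite times.

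Nonlinear stability at small redshift and nonlinear instability at large redshift are both posed as open problems in the introduction of [HLR]. To my knowledge, no static solution of this system with nonzero matter has been proved nonlinearly stable. The main obstacle is that the system is energy supercritical: the conserved quantities do not by themselves prevent a small amount of matter from forming a singularity.

We solve both problems, and the corresponding stability problem for shells.

### 1.2 The system

The metric is $-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2g_{S^2}$. For $x,v\in\mathbb R^3$ put
$$r=|x|,\quad w=x\cdot v/r,\quad L=|x\times v|^2,\quad \gamma=\sqrt{1+|v|^2},\quad y=w/\gamma .$$
All functions of $(x,v)$ are spherically symmetric. The moments of the distribution function $f\ge0$ are
$$(\rho,\,p,\,j,\,q)=\int\Big(\gamma,\ \gamma y^2,\ w,\ \frac{L}{r^2\gamma}\Big)f\,dv .$$
Let $M\ge 0$ be the mass of the black hole, with $M=0$ for a regular centre. On $r>2M$ the system is
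$$\partial_tf+e^{\mu-\lambda}\Big(\frac v\gamma\cdot\nabla_xf-\gamma G\,\frac xr\cdot\nabla_vf\Big)=0,\qquad G=e^{2\lambda}\Big(\frac m{r^2}+4\pi r(p-yj)\Big),\tag{1.1}$$
$$m=M+\int_{2M}^r4\pi\xi^2\rho\,d\xi,\quad e^{-2\lambda}=1-\frac{2m}r,\quad \mu'=e^{2\lambda}\Big(\frac m{r^2}+4\pi rp\Big),\quad\mu(t,\infty)=0.\tag{1.2}$$
It is standard [RR] that
$$\partial_t\lambda=-4\pi re^{\lambda+\mu}j,\qquad(\lambda+\mu)'=4\pi re^{2\lambda}(\rho+p),\qquad\lambda+\mu\le0 .\tag{1.3}$$
The ADM mass $m(t,\infty)$ is conserved. The characteristic flow preserves $f$, $L$ and the measure $e^\lambda dx\,dv$.

### 1.3 Static solutions and the linear criteria

Fix a static solution $(f_0,\lambda_0,\mu_0)$. Put $E=e^{\mu_0}\gamma$ and $V_L(r)=e^{\mu_0}\sqrt{1+L/r^2}$. Throughout we assume the following.

**(A1)** We have $f_0=\phi(E,L)$ for $r\ge r_b$ and $f_0=0$ for $r<r_b$. The profile $\phi\ge0$ is continuous on $[0,\infty)^2$, and $\{\phi>0\}=[0,E_0)\times\Lambda$ with $0<E_0<1$. On this set $\phi_E=\partial_E\phi$ is continuous, negative, and bounded on bounded subsets.

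**(A2)** If $M=0$, then $r_b=0$ and we put $r_1=0$. If $M>0$, then $3M\le r_b\le6M$ and $\inf_{L\in\Lambda}V_L(r_b)>E_0$, and we fix any $r_1\in(2M,3M)$.

Condition (A2) says that a potential barrier separates the shell from the black hole. Examples of profiles are $\Phi(1-E/E_0)$, called *isotropic*, and $\Phi(1-E/E_0)(L-L_0)_+^l$ with $l>0$. Here $\Phi(a)$ may be the King profile $(e^a-1)_+$ or a polytrope $a_+^k$ with $k\ge1$.

The set $\mathcal S=\{f_0>0\}$ is open and bounded. Let
$$H=L^2(\mathcal S,\nu),\qquad d\nu=e^{\lambda_0}|\phi_E|\,dx\,dv,$$
with norm $\|\cdot\|$. For $u\in H$, let $\rho_u,p_u,j_u$ be the moments of $|\phi_E|u$, and put
$$m_u=\int_{r_1}^r4\pi\xi^2\rho_u\,d\xi,\qquad\lambda_u=e^{2\lambda_0}m_u/r,\qquad W=e^{\mu_0-\lambda_0}(1+2r\mu_0').$$
The second variation of the energy–Casimir functional is
$$Q(u)=\|u\|^2-\int_{r_1}^\infty W\lambda_u^2\,dr .$$
The perturbations that preserve all Casimirs to first order form the space
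$$X=\{u\in H:\ u+Ey^2\lambda_u\perp k(E,L)\text{ for all bounded Borel }k\}.$$
Let $\mathcal T$ be the derivative along the static characteristic flow, and put
$$\mathcal Bh=-\mathcal Th-4\pi re^{\lambda_0+\mu_0}Ey\,(p_h-yj_h).$$
"Odd" and "even" refer to $v\mapsto-v$. The two linear criteria are:

**(S)** $Q(u)>0$ for all $u\in X\setminus\{0\}$.

**(U)** $Q(\mathcal Bh)<0$ for some odd $h\in D(\mathcal T)$.

Condition (U) says that the Antonov operator of [HLR, GRS], whose quadratic form is $Q(\mathcal Bh)$, has negative spectrum. Theorem 3(a) compares (S) with positivity of this operator.

### 1.4 Results

Let $\Omega=\{(x,v):r\ge r_1\}$. Let $\mathcal F_B$ be the set of data $\mathring f\in C^1_c$ with $0\le\mathring f\le B$ and with $\gamma\le B$, $L\le B$ on the support. If $M>0$ we also require $r>r_1$ on the support.

**Theorem 1 (stability).** *Assume (S). For every $B$ there are $\eta_0,C>0$ with the following property. If $\mathring f\in\mathcal F_B$ and $\eta:=\|\mathring f-f_0\|_{L^1}\le\eta_0$, then the classical solution exists for all $t\in\mathbb R$. For all $t$,*
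$$\|f(t)-f_0\|_{L^1\cap L^2(\Omega)}+\sup_{r\ge r_1}\big(|m-m_0|+|\lambda-\lambda_0|+|\mu-\mu_0|\big)\le C\sqrt\eta,$$
*and $|v|\le C$ on $\operatorname{supp}f(t)\cap\Omega$. If $M=0$, the spacetime is causally geodesically complete. If $M>0$, the accreted mass $m(t,r_1)-M$ is at most $C\eta$.*

The perturbation need not be pointwise small or preserve the Casimirs. It may contain particles that escape, cross the centre, or fall into the black hole.

**Theorem 2 (instability).** *Assume (U). There are $B,c>0$ and data $\mathring f_n\in\mathcal F_B$ converging to $f_0$ in $L^1\cap L^\infty$ such that*
$$\sup_r|m_n(t_n,r)-m_0(r)|\ge c$$
*at some time $t_n$ in the interval of classical existence. If $f_0\in C^1$, one can arrange that $\mathring f_n-f_0\to0$ in every $C^k$.*

**Theorem 3.** *Condition (S) holds in each of the following cases.*

*(a) The sets $\{r>r_b:V_L(r)<E\}$ with $\phi(E,L)>0$ are intervals, the radial periods in $\mathcal S$ are bounded, and $Q(\mathcal Bh)>0$ for all odd $h\in D(\mathcal T)\setminus\{0\}$. This covers the solutions satisfying (A1) and (A2) that are linearly stable in the sense of [GRS].*

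*(b) $M=0$, the profile is isotropic, and the central redshift $z=e^{-\mu_0(0)}-1$ is at most $1/25$.*

*(c) $M>0$ and $f_0$ is a shell with profile $\epsilon\,\Phi(1-E/E_0)(L-L_0)_+^l$, as constructed in §7.3, with $\epsilon$ small.*

For the King profile and the polytropes with $1\le k<3/2$, the isotropic clusters form one-parameter families indexed by the redshift [RaR, HR2]. Hadžić, Lin and Rein prove (U) along these families once the redshift is large. This is the negative energy direction behind [HLR, Theorem 1(a)]. Hence **these clusters are nonlinearly stable at small redshift and nonlinearly unstable at large redshift.**

Theorem 1 also applies to $f_0=0$, where (S) is vacuous.

**Corollary 4.** *Fix any spherically symmetric data $0\le f^{\rm in}\in C_c^1$. If the speed of light $c$ is large enough, the solution with regular centre is global and causally geodesically complete.*

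*Proof.* In our units the data are $cf^{\rm in}(x,cv)$. The symmetry $f\mapsto a^2f(at,ax,v)$ with $a=c^{-1/2}$ turns them into $f^{\rm in}(c^{-1/2}x,cv)$. These lie in a fixed $\mathcal F_B$ and have $L^1$ norm $O(c^{-3/2})$. ∎

**Scope.** All perturbations are spherically symmetric, and the stability is Lyapunov stability, not asymptotic stability. We do not treat the borderline case in which neither (S) nor (U) holds. We also do not treat non-monotone profiles, such as those of [J].

**Method.** The main new step is in §3. The force on a particle contains the local term $4\pi r(p-yj)$, which the conserved quantities do not control pointwise. But $p-yj$ is exactly the flux of radial momentum through the sphere that moves with the particle. Along every geodesic, the perturbation of the force is therefore a total derivative up to a small error. Together with a Morawetz-type escape function, this shows that closeness to $f_0$ in $L^1\cap L^2$ bounds all momenta uniformly in time.

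An exact energy identity (§4) and a compactness argument modelled on Guo–Rein [GR] then give stability. The same compactness gives instability, without any regularity of the growing mode.

By time reversal we consider only $t\ge0$. We enlarge $B$ so that $f_0$ obeys the bounds defining $\mathcal F_B$.

## 2. Preliminaries

### 2.1 Local theory

For $M=0$, Rein and Rendall [RR] proved the following. Nonnegative data in $C^1_c$ with $2m<r$ launch a unique classical solution. It continues beyond any finite time up to which $|v|$ stays bounded on the support.

The same statement follows for $M>0$. Since $|dr/dt|\le e^{\mu-\lambda}\le1-2M/r$, on a bounded time interval the matter stays in $r>2M+2a$ for some $a>0$. Replace the black hole by fixed regular Vlasov data of mass $M$ supported in $r<2M+a$. While a vacuum gap separates the two parts, the outer part solves the black hole problem. The inner part evolves as it would in isolation, with its time slowed by the factor $e^{\lambda+\mu}\le1$ evaluated in the gap. It therefore stays regular and separated for a time independent of the outer data. Making this replacement at the initial time, or shortly before a putative final time, gives existence, uniqueness and continuation.

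### 2.2 Geodesics and momentum balance

Parametrise a causal geodesic by $ds=e^{\mu-\lambda}dt$. For null geodesics read $\gamma=|v|$. Thus
$$1-y^2=(\mathfrak m+L/r^2)/\gamma^2,$$
with $\mathfrak m=1$ for timelike and $\mathfrak m=0$ for null geodesics. Put $\Gamma=G-\mu_0'$. Then
$$\frac{dr}{ds}=y,\qquad\frac{d\log E}{ds}=-y\Gamma,\qquad\frac{dy}{ds}=\frac L{r^3\gamma^2}-(1-y^2)(\mu_0'+\Gamma),\tag{2.1}$$
$$\Gamma=(e^{2\lambda-2\lambda_0}-1)\mu_0'+e^{2\lambda}\Big(\frac{m-m_0}{r^2}+4\pi r(p-p_0-yj)\Big).\tag{2.2}$$

If $M>0$, *a particle that leaves $\Omega$ has $y<0$ forever after, and so never returns.* Indeed, at any point with $y=0$ and $r<3M$,
$$G\ge\frac M{r(r-2M)}>\frac1r>\frac L{r^3\gamma^2},$$
so $dy/ds<0$ there.

Multiplying (1.1) by $r^2e^\lambda w$, integrating in $v$ and using (1.3) gives
$$\partial_t(r^2e^\lambda j)+\partial_r(r^2e^\mu p)=F:=re^\mu q-r^2e^\mu\mu'\rho-r^2e^\lambda(\partial_t\lambda)j .\tag{2.3}$$
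For $f_0$ this is the Tolman–Oppenheimer–Volkoff equation $(r^2e^{\mu_0}p_0)'=F_0$. In particular $\mu_0\in C^2$ on $r>2M$.

### 2.3 The linear operators

The static flow preserves $\nu$ and is $C^1$ on $\mathcal S'=\mathcal S\cap\{L>0\}$. So $\mathcal T$ is skew-adjoint, and the dense invariant subspace $C^1_c(\mathcal S')$ is a core. The operator $\mathcal B+\mathcal T$ is bounded and skew-symmetric. Hence $\mathcal B$ is skew-adjoint with the same domain and core. It reverses parity.

Integration by parts in $w$ at fixed $(r,L)$ gives
$$\int\gamma Ey^2|\phi_E|\,dv=-\int\gamma w\,\partial_wf_0\,dv=\rho_0+p_0 .\tag{2.4}$$
For $h$ in the core, $e^{\lambda_0+\mu_0}r^2\rho_{\mathcal Th}=(r^2e^{2\mu_0}j_h)'$. With (2.4) and (1.3), this gives $m_{\mathcal Bh}'=-(4\pi r^2e^{\mu_0-\lambda_0}j_h)'$. By density, for all odd $h\in D(\mathcal T)$,
$$\lambda_{\mathcal Bh}=-4\pi re^{\lambda_0+\mu_0}j_h,\qquad\mathcal Bh+Ey^2\lambda_{\mathcal Bh}=-\mathcal Th .\tag{2.5}$$

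## 3. A uniform bound on the momenta

This section uses neither (S) nor (U). For a solution with data in $\mathcal F_B$, define the continuous function
$$d(t)=\|f(t)-f_0\|_{L^1(\Omega)}+\|f(t)-f_0\|_{L^2(\Omega)}+m(t,r_1)-M .$$
Suppose that on $[0,T)$, for some $P\ge B$,
$$d(t)\le\delta,\qquad\gamma\le P\ \text{ on }\operatorname{supp}f(t)\cap\Omega .\tag{3.1}$$
Constants $c,C$ may depend on $f_0,r_1,B,P$, but not on $T$ or $\delta$. We take $\delta\le1$ small in terms of the same quantities. All estimates below are for $r\ge r_1$.

Since $f\le B$ and $L\le B$, and the $v$-support has volume at most $C\min(1,r^{-2})$, we have $\rho\le C(1+r)^{-2}$. Also $p,|j|,q\le\rho$. Cauchy–Schwarz gives $|m-m_0|\le Cd\min(r^{3/2},1)$. Since $|x|^{-1}\in L^2_{\rm loc}(\mathbb R^3)$, it also gives $\int r|p-p_0|\,dr\le Cd$. Inserting these in (1.2) and (1.3),
$$|\lambda-\lambda_0|\le\frac{Cd}{1+r},\qquad|\mu-\mu_0|\le\int_{r_1}^\infty|\mu'-\mu_0'|\,dr\le Cd,\tag{3.2}$$
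$$|\mu'|+|\lambda'|+|\partial_t\lambda|+|\Gamma|\le\frac{Cr}{(1+r)^2}.\tag{3.3}$$
The bound on $m-m_0$ also shows that the data in Theorem 1 satisfy $2m<r$.

**Lemma 5 (averaging the force).** *Assume (3.1). Consider a segment of a causal geodesic in $\{r\ge r_1,\ 0\le t<T\}$, and put $I=\int(1+r)^{-2}ds$. Let $b$ be one of $y$, $\ 1-y^2$, $\ \frac r{1+r}(1-y^2)$. Then*
$$\Big|\int b\,\Gamma\,ds\Big|\le\epsilon\,(1+I),\qquad\epsilon:=C\delta^{1/3},$$
*with $C$ independent of the geodesic.*

*Proof.* Put $J(t,r)=\int_r^\infty\xi^2e^\lambda j\,d\xi$. Since $j_0=0$, we have $|J|\le C\delta$. By (2.3) and its static version, along the geodesic
$$\frac{dJ}{dt}=r^2e^\mu(p-yj)-r^2e^{\mu_0}p_0+\int_r^\infty(F-F_0)\,d\xi .\tag{3.4}$$
By (3.2), (3.3) and the compact support of $\rho_0$, at radius $\xi$
$$|F-F_0|\le\frac C\xi\Big[\xi^2\big(|q-q_0|+|\rho-\rho_0|+|j|+\delta\rho_0\big)+|\mu'-\mu_0'|\Big].$$
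The bracket has integral $O(\delta)$, so the last term of (3.4) is $O(\delta/r)$. Comparing (3.4) with (2.2) gives
$$\Gamma=\frac{4\pi e^\lambda}r\frac{dJ}{ds}+O\Big(\frac\delta{r^2}\Big).\tag{3.5}$$

Let $0<a\le1$. Choose a cutoff $0\le\zeta(r)\le1$ with $\zeta=0$ for $r\le a$, $\zeta=1$ for $r\ge2a$, and $|\zeta'|\le C/r$. By (3.3),
$$\Big|\int(1-\zeta)b\,\Gamma\,ds\Big|\le CaI .$$
By (2.1) and (3.3), $|dy/ds|+|d\lambda/ds|\le C/r$. Hence $\big|\frac d{ds}(\zeta be^\lambda/r)\big|\le Cr^{-2}\mathbf 1_{r\ge a}$. Inserting (3.5) and integrating by parts,
$$\Big|\int\zeta b\,\Gamma\,ds\Big|\le\frac{C\delta}a+\frac{C\delta}{a^2}I .$$
Take $a=\delta^{1/3}$. ∎

Choose $C_0$, depending only on $f_0$ and $r_1$, with $0\le\mu_0'\le C_0r(1+r)^{-3}$. Put $E_*(L)=\sqrt{2+2C_0(1+L)}$.

**Lemma 6.** *Assume (3.1) with $\epsilon\le1/10$. Every causal geodesic satisfies $E(t)\le2\max\{E(0),E_*(L)\}$ for as long as it stays in $r\ge r_1$.*

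*Proof.* Consider a segment on which $E\ge E_*(L)$, and hence $\gamma\ge E_*(L)$. Let $\Theta=ry/(1+r)$. Then $|\Theta|\le1$, and $\Theta$ is continuous also when the geodesic crosses the centre. By (2.1),
$$\begin{aligned}\frac{d\Theta}{ds}+\frac{r(1-y^2)}{1+r}\Gamma&=\frac1{(1+r)^2}\Big[y^2+\frac{(1+r)L}{r^2\gamma^2}-\frac{(1+r)\mu_0'\,(\mathfrak m r+L/r)}{\gamma^2}\Big]\\&\ge\frac1{(1+r)^2}\Big[1-\frac{1+C_0(1+L)}{\gamma^2}\Big]\ge\frac1{2(1+r)^2}.\end{aligned}$$
Lemma 5 gives $I/2\le2+\epsilon(1+I)$, so $I\le21/4$. By (2.1) and Lemma 5 again, $\log E$ changes by at most $\epsilon(1+I)\le5/8<\log2$ on the segment. ∎

The bound in Lemma 6 does not depend on $P$. We now fix
$$P=3e^{-\mu_0(r_1)}\max\{B,E_*(B)\}.$$

**Proposition 7.** *There is $\delta_1>0$ such that, if $d\le\delta_1$ on $[0,T)$, then (3.1) holds there with $\delta=\delta_1$. If moreover $T<\infty$, the solution continues beyond $T$.*

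*Proof.* A particle in $\Omega$ has been in $\Omega$ at all earlier times. So, while (3.1) holds, Lemma 6 improves $\gamma\le P$ to $\gamma\le2P/3$. The first claim follows by continuity. For $M=0$ the second follows from §2.1.

For $M>0$ we must also bound the momenta in $r<r_1$ on finite time intervals. All particles there are ingoing, so $p\le|j|$ and
$$p-yj\le|j|(1-|y|)\le\rho(1-y^2)\le C\rho/\gamma^2 .$$
Let $\bar P(t)$ be the largest value of $\gamma$ on the support up to time $t$. Then $\rho\le C\bar P^2$. We have
$$\frac{d\log\gamma}{dt}=|y|e^{\lambda+\mu}\Big(\frac m{r^2}+4\pi r(p-yj)\Big),$$
and so $d\gamma^2/dt\le C\bar P^2$. Gronwall's inequality bounds $\bar P$ on $[0,T)$. ∎

The next lemma shows that particles which cross the barrier keep an energy above $E_0$. For $M>0$, choose $\kappa>0$ with $V_L(r_b)\ge E_0e^{3\kappa}$ for all $L\in\Lambda$.

**Lemma 8.** *Let $M>0$ and $d\le\delta_1$, with $\delta_1$ small enough. A particle of the solution with $L\in\Lambda$ that starts in $r>r_b$ satisfies $E\ge E_0e^\kappa$ whenever $r_1\le r\le r_b$.*

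*Proof.* On $[r_1,r_b]$ the static metric is Schwarzschild. So $V_L'$ has the sign of $M-L(r-3M)/r^2$, which is nonincreasing in $r$ for $r\le6M$. Thus $V_L'(r)\le0$ implies $V_L(r)\ge V_L(r_b)$. By compactness, $V_L'\ge c>0$ on
$$\{(r,L):\ r_1\le r\le r_b,\ \ 0\le L\le B,\ \ V_L(r)\le e^{-\kappa}V_L(r_b)\}.$$

At $r=r_b$ the particle has $E\ge E_0e^{3\kappa}$. If the lemma fails, there is a segment in $r_1\le r\le r_b$ on which $E\le E_0e^{2\kappa}$ and $\log E$ drops by $\kappa$. Since $V_L\le E$, the segment lies in the set above. By (2.1) and $1-y^2\ge P^{-2}$,
$$\frac{dy}{ds}=-(1-y^2)\Big(\frac{V_L'}{V_L}+\Gamma\Big)\le-c-(1-y^2)\Gamma .$$
By Lemma 5, its parameter length $\ell$ satisfies $c\ell\le2+\epsilon(1+\ell)$. So $\ell\le C$, and $\kappa\le\epsilon(1+C)$. This is false for small $\delta_1$. ∎

## 4. The energy identity

In this section $d\le\delta_1$ on the time interval considered.

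Put $E_L=E_0$ for $L\in\Lambda$ and $E_L=0$ otherwise. Extend $\phi$ to negative energies by $\phi(e,L)=\phi(0,L)-e$. Then $\phi(\cdot,L)$ is a decreasing bijection from $(-\infty,E_L]$ to $[0,\infty)$, and it is uniformly Lipschitz for $L\le B$. Let $\mathcal E(\cdot,L)$ be its inverse, and define
$$\chi(a,L)=-\int_0^a\mathcal E(\xi,L)\,d\xi,\qquad\mathfrak e=\chi(f,L)-\chi(f_0,L)+E(f-f_0).$$
In this formula, for a particle in $r<r_1$, we freeze $E$ at the value it had on crossing $r=r_1$.

We have $|\mathfrak e|\le C|f-f_0|$. For $r>r_b$ we have $\mathcal E(f_0,L)=\min(E,E_L)$. Therefore
$$\mathfrak e\ge c(f-f_0)^2+(E-E_L)_+f\quad(r>r_b),\qquad\quad\mathfrak e\ge(E-E_L)f\quad(r\le r_b).\tag{4.1}$$
Put
$$\mathcal W(t)=\int_{r_1}^\infty W\big(\cosh(\lambda-\lambda_0)-1\big)\,dr .$$

**Lemma 9.** *The quantity $\int_{r>2M}e^\lambda\mathfrak e\,dx\,dv-\mathcal W(t)$ is constant in time.*

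*Proof.* At fixed $(r,L)$ we have $\partial_w(\chi(f_0,L)+Ef_0)=e^{\mu_0}yf_0$. Integrating by parts against $w$ gives
$$\int(\chi(f_0,L)+Ef_0)\,dv=-e^{\mu_0}p_0 .$$
Hence
$$\int_\Omega e^\lambda\mathfrak e=\int_\Omega e^\lambda\chi(f,L)+\int_{r_1}^\infty e^{\lambda+\mu_0}(m'+4\pi r^2p_0)\,dr .$$
From $2m=r(1-e^{-2\lambda})$ and $8\pi r^2p_0=e^{-2\lambda_0}(1+2r\mu_0')-1$ we obtain the pointwise identity
$$e^{\lambda+\mu_0}(m'+4\pi r^2p_0)=W\cosh(\lambda-\lambda_0)-(re^{\mu_0-\lambda})'.$$
Subtract the same identity for $f=f_0$ and integrate. This gives
$$\int_\Omega e^\lambda\mathfrak e-\mathcal W=\int_\Omega e^\lambda\chi(f,L)+m(t,\infty)+\big(re^{\mu_0-\lambda}\big)\big|_{r=r_1}+\text{const}.$$
Now add $\int_{r<r_1}e^\lambda(\chi(f,L)+Ef)$ to both sides. The total integral of $e^\lambda\chi(f,L)$ and the ADM mass are conserved. The integral $\int_{r<r_1}e^\lambda Ef$ changes only by inflow, at the rate $-4\pi r^2e^{\mu+\mu_0}j|_{r=r_1}$. By (1.3), the boundary term changes at the opposite rate. ∎

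Let $N(t)=\int_{r\le r_b}e^\lambda f\,dx\,dv$, which is zero if $M=0$. By (4.1) and Lemma 8, there is $c_1>0$ such that $\mathfrak e\ge c_1f$ in $r\le r_b$, except possibly on particles that started in $r\le r_b$. Those particles have total number $N(0)$ and satisfy $\mathfrak e\ge-f$. Define
$$\mathcal D(t)=\int_{r>r_b}e^\lambda\mathfrak e\,dx\,dv+c_1N(t).$$
Lemma 9 and (3.2) now give
$$\mathcal D(t)\le\mathcal W(t)+C\mathcal D(0),\qquad\mathcal D(0)\le C\eta,\qquad\mathcal W\le Cd^2 .\tag{4.2}$$
We also have
$$d^2\le C\mathcal D,\qquad m(t,r_1)-M\le PN\le C\mathcal D .\tag{4.3}$$
For the second bound, note that the mass flux through $r_1$ is $e^{-\lambda}\gamma\le P$ times the particle flux. For the first, (4.1) gives $\|f-f_0\|_{L^2(\Omega)}^2\le C\mathcal D$. This controls the $L^1$ norm on the bounded set $\{r>r_b,\ E\le(1+E_0)/2\}$. On the rest of $\Omega$ the $L^1$ norm is at most $C\mathcal D$. Since $d\le1$, (4.3) follows.

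**Lemma 10 (compactness).** *Let $f_n$ be solutions as above, each evaluated at some time. Suppose $\mathcal D_n\le C\varepsilon_n^2$ with $\varepsilon_n\to0$, and put $g_n=(f_n-f_0)/\varepsilon_n$. Along a subsequence there is $u\in H$ such that:*

1. *$g_n\rightharpoonup|\phi_E|u$ in $L^2(\mathcal S)$, and $g_n\to0$ in $L^1(\Omega\setminus\mathcal S)$.*
2. *$(m_n-m_0)/\varepsilon_n\to m_u$ and $(\lambda_n-\lambda_0)/\varepsilon_n\to\lambda_u$ pointwise and boundedly, and $\mathcal W_n/\varepsilon_n^2\to\frac12\int W\lambda_u^2\,dr$.*
3. *$\frac12\|u\|^2\le\liminf\mathcal D_n/\varepsilon_n^2$.*

*Proof.* By (4.3), $g_n$ is bounded in $L^1\cap L^2(\Omega)$. Let $g$ be a weak limit on $\mathcal S$, and put $u=g/|\phi_E|$.

Off $\mathcal S$ we have $g_n\ge0$. Its integral over $r_1\le r\le r_b$ is $O(\varepsilon_n)$. By (4.1), its integral over $\{r>r_b,\ E-E_L\ge a\}$ is $O(\varepsilon_n/a)$. The measure of $\{r>r_b,\ 0\le E-E_L\le a\}$ tends to zero with $a$, and there we use the $L^2$ bound. This proves (1).

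The pointwise limits in (2) follow from (1), since the accreted mass is $O(\varepsilon_n^2)$. The limit of $\mathcal W_n/\varepsilon_n^2$ follows from (3.2) and dominated convergence.

For (3), Young's inequality for the convex function $f\mapsto\mathfrak e$ gives, on $\mathcal S$ and for every real $k$,
$$\mathfrak e\ge k(f-f_0)-\int_0^k\big(\phi(E-\xi,L)-\phi(E,L)\big)\,d\xi .$$
Take $k=\varepsilon_n\psi$ with $\psi$ bounded. Since $\phi$ is Lipschitz in $E$, dominated convergence gives
$$\liminf\mathcal D_n/\varepsilon_n^2\ge\int_{\mathcal S}\big(\psi u-\tfrac12\psi^2\big)\,d\nu .$$
Take $\psi=u\mathbf 1_{|u|\le R}$ and let $R\to\infty$. This proves $u\in H$ and (3). ∎

## 5. Proof of Theorem 1

We claim that there are $\delta_2\in(0,\delta_1]$ and $C$ such that
$$d\le\delta_2\ \text{ on }[0,t]\quad\Longrightarrow\quad\mathcal D(t)\le C\eta .\tag{5.1}$$

Suppose not. Then there are solutions with $d_n\le1/n$ on $[0,t_n]$ and $\varepsilon_n^2:=\mathcal D_n(t_n)>n\eta_n$. By (4.2), $\varepsilon_n\to0$. Apply Lemma 10 at the times $t_n$. With (4.2), it gives
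$$\tfrac12\|u\|^2\le1\le\tfrac12\int W\lambda_u^2\,dr .$$
So $u\ne0$ and $Q(u)\le0$. We show that $u\in X$, which contradicts (S).

Let $\Psi(a,L)$ be a polynomial with $\Psi(0,L)=0$. The Casimir $\int_{r>2M}e^\lambda\Psi(f,L)$ is conserved. Initially it differs from its static value by $O(\eta_n)$, because $|\lambda_n(0)-\lambda_0|\le C\eta_n/r$. The part outside $\Omega$ is $O(N_n)$. Hence, at time $t_n$,
$$\int_\Omega\big(e^{\lambda_n}\Psi(f_n,L)-e^{\lambda_0}\Psi(f_0,L)\big)=O(\varepsilon_n^2).$$
Divide by $\varepsilon_n$ and expand to first order. The remainder is $O(\varepsilon_n\|g_n\|_{L^2}^2)$, so Lemma 10 gives
$$\int_{\mathcal S}e^{\lambda_0}\big(\Psi_a(f_0,L)|\phi_E|u+\lambda_u\Psi(f_0,L)\big)\,dx\,dv=0 .$$
Integration by parts in $w$ shows that $\int\Psi(f_0,L)\,dv=\int\Psi_a(f_0,L)|\phi_E|Ey^2\,dv$. Thus $u+Ey^2\lambda_u$ is orthogonal to all polynomials in $(f_0,L)$, and therefore to all bounded Borel functions of $(f_0,L)$. Since $E=\mathcal E(f_0,L)$ on $\mathcal S$, we get $u\in X$. This proves (5.1).

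Now let $\eta$ be small. Initially $d\le\eta+\sqrt{B\eta}<\delta_2$. As long as $d\le\delta_2$, (5.1) and (4.3) give $d\le C\sqrt\eta\le\delta_2/2$. By continuity this holds on the whole interval of existence. By Proposition 7 that interval is unbounded and $\gamma\le P$ on $\operatorname{supp}f\cap\Omega$. The remaining estimates follow from (3.2) and (4.3).

Finally let $M=0$. Along a causal geodesic, $|dx/dt|\le1$ and $|d\log\gamma/dt|\le C$, so it exists for all $t$. By Lemma 6, $\gamma$ is bounded along it. Its affine parameter $\tau$ satisfies $d\tau/dt=e^\mu/\gamma\ge c>0$, so it is complete. ∎

## 6. Proof of Theorem 2

### 6.1 The linearised equation

Define bounded operators on $H$ by
$$\mathcal Ku=-r^{-1}WEy\,\lambda_u,\qquad\mathcal Rh=4\pi e^{\lambda_0+\mu_0}WEy\,j_h .$$
The operator $\mathcal R$ is symmetric. By (2.5), for odd $h\in D(\mathcal T)$ we have $\mathcal{KB}h=\mathcal Rh$ and $\langle\mathcal Rh,h\rangle=\int W\lambda_{\mathcal Bh}^2\,dr$. So the Antonov operator $\mathcal L=-\mathcal B^2-\mathcal R$ is self-adjoint on the odd functions and has quadratic form $Q(\mathcal Bh)$.

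By (U), $\mathcal L$ has negative spectrum. It has at most countably many eigenvalues. We can therefore fix $\alpha>0$ such that $-\alpha^2$ is not an eigenvalue and the spectrum meets $(-\infty,-\alpha^2)$.

A *weak solution* is a weakly continuous curve $u(t)\in H$ with
$$\frac d{dt}\langle u,\psi\rangle=-\langle u,\mathcal B\psi\rangle+\langle\mathcal Ku,\psi\rangle\qquad\text{for all }\psi\in D(\mathcal T).\tag{6.1}$$
Split $u=u_e+u_o$ into even and odd parts. Testing with even $\psi$ gives
$$u_e(t)-u_e(t')=\mathcal B\int_{t'}^tu_o .$$
Testing with odd $\psi\in D(\mathcal L)$ then gives $\frac{d^2}{dt^2}\langle u_o,\psi\rangle=-\langle u_o,\mathcal L\psi\rangle$. For compact $I\subset\mathbb R$, let $\Pi_I$ be the spectral projection of $\mathcal L$. Then $u_I=\Pi_Iu_o$ solves $\ddot u_I=-\mathcal Lu_I$, an equation with a bounded operator.

**Lemma 11.** *A weak solution on $\mathbb R$ with $\|u(t)\|\le Ce^{\alpha t}$ for all $t\in\mathbb R$ vanishes.*

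*Proof.* Let $I\subset(-\infty,-\alpha^2)$. Then $u_I=e^{tA}a+e^{-tA}b$, where $A=\sqrt{-\mathcal L}\ge\alpha'>\alpha$ on the range of $\Pi_I$. Letting $t\to\pm\infty$ gives $a=b=0$.

Let $I\subset(-\alpha^2,\infty)$. Then the propagator is $O(e^{\alpha'|t|})$ for some $\alpha'<\alpha$. Both $u_I$ and $\ddot u_I$, and hence $\dot u_I$, are $O(e^{\alpha t})$. Solving forward from a time that tends to $-\infty$ gives $u_I=0$.

Since $-\alpha^2$ is not an eigenvalue, $u_o=0$. Then $u_e$ is constant, and so it is zero. ∎

### 6.2 Limits of nonlinear solutions

Let $g=f-f_0$ and $\psi\in C^1_c(\mathcal S')$. Along characteristics in $\mathcal S$, (2.1) gives $dg/ds=-|\phi_E|Ey\Gamma$. Since the flow preserves $e^\lambda dx\,dv$,
$$\frac d{dt}\int e^\lambda g\psi=\int e^\mu\Big(e^{\lambda_0-\mu_0}g\,\mathcal T\psi-|\phi_E|Ey\Gamma\psi-\gamma\Gamma g\,\partial_w\psi\Big).\tag{6.2}$$
By (2.2), $\|\Gamma\|_{L^2(\operatorname{supp}\psi)}\le C_\psi d$. So the right side is $O(d)$, and its last term is $O(d^2)$.

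Suppose that solutions $f_n$ with $d_n\le\delta_1$ satisfy $\mathcal D_n(t)\le C\varepsilon_n^2e^{2\alpha t}$, where $\varepsilon_n\to0$. By (6.2), the functions $t\mapsto\int e^{\lambda_n}g_n\psi$ are locally equicontinuous. Take a diagonal subsequence for a countable dense set of $\psi$. Along it, the conclusions of Lemma 10 hold at every $t$, with $\|u(t)\|\le Ce^{\alpha t}$. By (2.2),
$$\Gamma_n/\varepsilon_n\rightharpoonup(2\mu_0'+1/r)\lambda_u+4\pi re^{2\lambda_0}(p_u-yj_u)\quad\text{in }L^2(\operatorname{supp}\psi).$$
Divide (6.2) by $\varepsilon_n$, integrate in time and pass to the limit. This gives (6.1) for $\psi$ in the core, and hence for all $\psi\in D(\mathcal T)$. So $u$ is a weak solution.

### 6.3 The unstable data

Choose a compact $I\subset(-\infty,-\alpha^2)$ and $h\ne0$ in the range of $\Pi_I$. Choose $h_n\to h$ in $H$ with $|\phi_E|h_n\in C_c^\infty(\mathcal S)$, and put
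$$\mathring f_n=f_0+\tau_n|\phi_E|h_n .$$
For fixed $n$, we have $\mathfrak e/\tau_n^2\to\frac12|\phi_E|h_n^2$ uniformly as $\tau_n\to0$. So we can let $\tau_n\to0$ fast enough that $\mathring f_n\ge0$, that $\mathring f_n-f_0\to0$ in every $C^k$, and that
$$\mathcal D_n(0)\le C\tau_n^2 .$$
If $f_0\notin C^1$, we also mollify $\mathring f_n$, with an error of at most $\tau_n^2$ in $L^1\cap L^\infty$. The data lie in a fixed $\mathcal F_B$.

Suppose that $\sup_td_n(t)\to0$, where the supremum is over the interval of existence. By Proposition 7 the solutions are global for large $n$. By (4.2), $\sup_t\mathcal D_n\to0$. Put
$$A_n=\sup_{t\ge0}e^{-\alpha t}\mathcal D_n(t)^{1/2}.$$

*Case 1: $A_n/\tau_n$ is bounded along a subsequence.* Apply §6.2 with $\varepsilon_n=\tau_n$. We obtain a weak solution on $t\ge0$ with $u(0)=h$ and $\|u(t)\|\le Ce^{\alpha t}$. Since $u_e(0)=0$, we have $\dot u_I(0)=0$. So $u_I=\cosh(t\sqrt{-\mathcal L})h$, which grows faster than $e^{\alpha t}$. This is a contradiction.

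*Case 2: $A_n/\tau_n\to\infty$.* Choose $t_n$ with $e^{-\alpha t_n}\mathcal D_n(t_n)^{1/2}\ge A_n/2$, and put $\varepsilon_n=\mathcal D_n(t_n)^{1/2}$. Then $\varepsilon_n\to0$, $\tau_n/\varepsilon_n\to0$, and
$$\mathcal D_n(t_n+t)\le4\varepsilon_n^2e^{2\alpha t}\qquad(t\ge-t_n).$$
Put $g_n(t)=(f_n(t_n+t)-f_0)/\varepsilon_n$ for $t\ge-t_n$, and $g_n(t)=0$ for earlier $t$. The jump at $-t_n$ is $O(\tau_n/\varepsilon_n)$ in $L^2$, so it disappears in the limit. The argument of §6.2 yields a weak solution on $\mathbb R$ with $\|u(t)\|\le Ce^{\alpha t}$. By (4.2) and Lemma 10,
$$1\le\tfrac12\int W\lambda_{u(0)}^2\,dr .$$
This contradicts Lemma 11.

Hence, along a subsequence, $d_n$ reaches a fixed value $\delta\in(0,\delta_1]$. At the first time it does so, (4.2) and (4.3) give $\mathcal W_n\ge c$ for large $n$. Since $|\lambda_n-\lambda_0|\le C\min\{1,\ r^{-1}\sup|m_n-m_0|\}$, we have $\mathcal W_n\le C\sup|m_n-m_0|$. ∎

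## 7. Proof of Theorem 3

### 7.1 Part (a)

Odd functions lie in $X$, and $Q(u)=Q(u_e)+\|u_o\|^2$. It is therefore enough to show that every even $u\in X$ equals $\mathcal Bh$ for some odd $h$.

Let $\tau$ be the time along a static orbit, measured from the pericentre. Then $d\nu=4\pi^2|\phi_E|\,d\tau\,dE\,dL$. Almost every $(E,L)$ labels a single periodic orbit in the $(r,w)$-plane. So $U=u+Ey^2\lambda_u$ has mean zero on almost every orbit.

Put $h=-\int_0^\tau U\,d\tau'$. This function is odd and vanishes at both turning points. Since the periods are bounded, $h\in D(\mathcal T)$, and $\mathcal Th=-U$. By (2.5), $\tilde u=u-\mathcal Bh$ satisfies $\tilde u=-Ey^2\lambda_{\tilde u}$. By (2.4) this gives $m_{\tilde u}'=-(\lambda_0+\mu_0)'m_{\tilde u}$. Hence $m_{\tilde u}=0$ and $\tilde u=0$. ∎

### 7.2 Part (b)

We use a relativistic form of the Kandrup–Sygnet substitution [KS]; compare [HR1]. We drop the subscript $0$ and put $\sigma=\lambda'+\mu'$ and $\beta=1-\gamma^{-2}$.

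*Bounds on the static solution.* We have $e^{2\lambda}\le e^{-2\mu}\le(1+z)^2\le13/12$. On $\mathcal S$ we have $\gamma\le e^{-\mu}$, so $y^2\le\beta\le1/13$, and therefore $p\le\rho/39$. Since $\rho$ is nonincreasing, $m\ge4\pi r^3\rho/3$. Thus (1.2) and (1.3) give
$$\sigma\le3\mu',\qquad r\mu'\le\frac{14}{13}\cdot\frac{e^{2\lambda}-1}2<0.045 .\tag{7.1}$$

*An oscillator equation.* Let $\theta=re^{-\mu}y$. By (2.1),
$$\mathcal T\theta=k(r,E):=e^{-\lambda}\big(1-r\mu'-e^{2\mu}E^{-2}\big).$$
Hence $\mathcal T^2\theta=-\omega\theta$ with $\omega=-r^{-1}e^{2\mu-\lambda}\partial_rk$. The angular Einstein equation
$$\mu''+(\mu'-\lambda')(\mu'+1/r)=8\pi e^{2\lambda}p$$
gives
$$\omega=\frac{e^{2\mu-2\lambda}}r\Big[\sigma(1+\beta)+\mu'(1-3\beta-r\mu')+8\pi re^{2\lambda}p\Big].$$
By (7.1), $\omega\ge c\,m/r^3\ge c'>0$ on $\mathcal S$, and
$$\omega\ge\frac{4-0.045}3\cdot\frac{e^{2\mu-2\lambda}\sigma}r .\tag{7.2}$$

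At fixed $(E,L)$ we have $\theta^2=r^2(e^{-2\mu}-E^{-2})-L/E^2$. The $r$-derivative of this expression has the sign of $k$, and $k$ is strictly decreasing on $\{e^\mu<E\}$. So $\{V_L<E\}$ is an interval. Since $\omega\ge c'$, Sturm comparison bounds the periods. By §7.1 it remains to consider $u=\mathcal Bh$ with $h$ odd.

*The estimate.* On the outgoing half of an orbit, $\theta$ is a positive solution of $\ddot\theta+\omega\theta=0$, and $h$ vanishes at both ends. Writing $h=\theta\tilde h$, first for $h$ of compact support, gives $\int(\dot h^2-\omega h^2)\,d\tau\ge0$. Hence
$$\|\mathcal Th\|^2\ge\int\omega h^2\,d\nu .$$
Put $Z^2=\int e^{\mu-\lambda}\lambda_u^2\,dr$. By (2.4) and Cauchy–Schwarz, $j_h^2\le e^{-\mu}(\rho+p)\int|\phi_E|h^2\,dv$. With (2.5) this gives
$$Z^2\le\int\frac{e^{2\mu-2\lambda}\sigma}r\,h^2\,d\nu .$$
So (7.2) yields $\|\mathcal Th\|\ge1.148\,Z$. Next, (2.4) and (7.1) give
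$$\|Ey^2\lambda_u\|^2\le\frac1{13}\int e^{\mu-\lambda}r\sigma\lambda_u^2\,dr\le\frac{0.135}{13}Z^2\le(0.102\,Z)^2 .$$
By (2.5), $\|u\|\ge1.046\,Z$, so $\|u\|^2\ge1.094\,Z^2$. On the other hand, (7.1) gives $\int W\lambda_u^2\,dr\le1.09\,Z^2$. Therefore
$$Q(u)\ge\Big(1-\frac{1.09}{1.094}\Big)\|u\|^2 .\qquad∎$$

### 7.3 Part (c)

We recall the construction of small shells, following [R, GRS]. Fix $L_0>12M^2$. The Schwarzschild potential $V_{L_0}$ has a local maximum at some $r_b\in(3M,6M)$. Fix $\hat E<\min\{1,V_{L_0}(r_b)\}$ above its local minimum.

With $Y=\log E_0-\mu_0$, the ansatz turns (1.2) into a locally Lipschitz ODE for $(m_0,Y)$. Solve it outward from $r_b$ with
$$m_0(r_b)=M,\qquad Y(r_b)=\log\hat E-\tfrac12\log(1-2M/r_b),$$
and take vacuum for $r<r_b$. For $\epsilon=0$, $Y$ is negative at some radius $R$. By continuous dependence the same holds for small $\epsilon$, and the solution is vacuum beyond $R$. Put $E_0=e^{Y(\infty)}<1$.

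This gives a nontrivial shell satisfying (A1) and (A2). Its support, and its metric on $r\ge r_b$, are bounded uniformly in $\epsilon$, while $|\phi_E|\le C\epsilon$ on $\mathcal S$. Cauchy–Schwarz gives $m_u^2\le C\epsilon\|u\|^2$, and $m_u=0$ for $r\le r_b$. Hence $Q(u)\ge(1-C\epsilon)\|u\|^2$ on all of $H$. ∎
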